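\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsfonts,amsmath}
\newtheorem{defin}{Definition}
\newtheorem{prop}{Proposition}
\newtheorem{remark}{Remark}
\newtheorem{cor}{Corollary}
\newtheorem{theor}{Theorem}
\newtheorem{lemma}{Lemma}
\numberwithin{equation}{section}
\newcommand{\A}{\mathcal A}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}

\title{On geodesic equivalence of sub-Lorentzian and sub-pseudo-Riemannian metrics on bracket-generating distributions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study pairs of metrics of arbitrary signature on a bracket-generating distribution that have the same unparametrized geodesics. First, with no restriction on the signature or on the distribution, we construct a family of quadratic integrals and prove Weyl's theorem: two such metrics that are conformal differ by a constant factor. Secondly, near a regular point we classify all pairs in which one metric is sub-Lorentzian, together with a large class of pairs of higher index. Each of them is glued from a classical pseudo-Riemannian pair and from blocks of three explicit types, two of which do not exist in definite signature. The main tool is the fact, proved here, that a generic sub-Lorentzian geodesic is not abnormal. Finally we show that the hypothesis on the index is sharp: in index two there are geodesically equivalent metrics whose variables do not separate.
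\end{abstract}

\section{Introduction}

Let $D$ be a bracket-generating distribution of rank $m\geq2$ on a connected $n$-dimensional manifold $M$. All objects are $C^\infty$. By a \emph{metric} on $D$ we mean a field $g$ of nondegenerate symmetric bilinear forms on the spaces $D(q)$. The \emph{index} of a form of signature $(a,b)$ is $\min(a,b)$. Up to sign, metrics of index $0$ are sub-Riemannian and metrics of index $1$ are sub-Lorentzian \cite{Gr}.

The inverse of $g$ is a section $\sigma$ of ${\rm Sym}^2D$, called the \emph{cometric}. We also regard it as a map $T^*M\to D$, and we put
$$v=\sigma\lambda,\qquad h(\lambda)=\tfrac12\la\lambda,\sigma\lambda\ra,\qquad \lambda\in T^*M .$$
An \emph{extremal} is an integral curve of the Hamiltonian field $\vec h$ with $v\neq0$. A \emph{geodesic} is the projection of an extremal to $M$. For a second metric $\bar g$ we write $\bar\sigma$ and $\bar h$.

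\begin{defin}
The metrics $g$ and $\bar g$ are geodesically equivalent at $q_0$ if, near $q_0$, every geodesic of either one is a reparametrized geodesic of the other.
\end{defin}

Write $\bar g=g(S\cdot,\cdot)$. It is convenient to replace the transition operator $S$ by the $g$-self-adjoint operator $L=|\det S|^{1/(m+1)}S^{-1}$. Then
\begin{equation}\label{defL}
\bar\sigma=\delta\,L\sigma,\qquad \delta=|\det L| .
\end{equation}
Interchanging the metrics replaces $L$ by $L^{-1}$. An eigenvalue of $L$ is called \emph{derogatory} if it has at least two Jordan blocks.

\begin{defin}
A point is regular for the pair $(g,\bar g)$ if the number of distinct eigenvalues of $L$ and the sizes of their Jordan blocks are constant near it.
\end{defin}

Regular points form an open dense set.

For $D=TM$ the description of equivalent pairs goes back to Beltrami. The Riemannian case was settled by Levi-Civita \cite{LC}. In indefinite signature, where $L$ may have Jordan blocks and complex eigenvalues, the answer in all dimensions is due to Bolsinov and Matveev \cite{BM1,BM2}.

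For $D\neq TM$ the problem was raised by Zelenko \cite{Z}. He reduced it to the existence of an orbital diffeomorphism between the flows of extremals, and solved it for contact and quasi-contact distributions. Jean, Maslovskaya and Zelenko \cite{JMZ1} conjectured that the variables separate for every equivalent sub-Riemannian pair, as they do in Levi-Civita's theorem. They proved this for the nilpotent approximation and found one quadratic integral. In \cite{JMZ2} they proved Weyl's theorem under assumptions on complex abnormal extremals. After the work of Lin and Zelenko \cite{LZ}, Sinkule and Zelenko \cite{SZ} proved the conjecture for distributions of step $2$.

All these papers on proper distributions deal with definite metrics, and we know of no earlier classification in indefinite signature. Jordan blocks are not the only new difficulty. The reduction to an orbital diffeomorphism needs a generic geodesic not to be abnormal. For definite metrics this is proved by means of length minimizers (see \cite{ABR}). In general signature it is false: every geodesic may be abnormal. We show that the dividing line, both for this property and for the separation of variables, runs between index $1$ and index $2$.

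The paper is organized as follows. In Section 2 we compare the two symplectic forms that an equivalent pair induces on the space of geodesics. For $D=TM$ this idea is due to Matveev and Topalov \cite{MT} and to Tabachnikov \cite{T}. It gives quadratic integrals and Weyl's theorem in every signature (Theorem \ref{weyl}). In Section 3 we prove that for a metric of index at most $1$ a generic geodesic is not abnormal (Theorem \ref{ample}). The proof is infinitesimal and does not use minimizers. Section 4 treats an operator $L$ with a single constant eigenvalue.

Section 5 contains the main result, Theorem \ref{main}. It gives normal forms at a regular point for all equivalent pairs in which $g$ is sub-Lorentzian, on distributions of any rank and step. It also covers metrics of any signature, provided that the derogatory eigenvalues are real and their root spaces have index at most $1$. Definite metrics occur as factors of Lorentzian ones, so they are treated along the way; for them the statement is the one proposed in \cite{JMZ1}. In Section 6 we show that the theorem fails as soon as one root space has signature $(2,2)$ (Theorem \ref{counter}). We do not classify the pairs with root spaces of this kind, and we do not consider non-regular points.

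\section{Geodesic equivalence and integrals of the extremal flows}

{\bf 2.1 Lifts of a horizontal curve.} Let $\pi:T^*M\to M$ be the projection, $\theta$ the tautological form, $\omega=d\theta$ and $X=\vec h$, so that $\iota_X\omega=-dh$. We identify vertical vectors with covectors. Then $\omega(\eta,Y)=\la\eta,\pi_*Y\ra$ for vertical $\eta$. The superscript $\angle$ denotes the $\omega$-orthogonal complement.

Let $X_1,\dots,X_m$ be a local frame of $D$, and let $\dot\gamma=\sum u_iX_i$. A curve $\lambda(t)$ over $\gamma$ is an extremal if and only if, for every vector field $y$,
\begin{equation}\label{lift}
\lambda|_D=g(\dot\gamma,\cdot),\qquad
\frac d{dt}\la\lambda,y\ra=\sum_i u_i\la\lambda,[X_i,y]\ra+\frac12\sum_{i,k}u_iu_k\,y\bigl(g(X_i,X_k)\bigr).
\end{equation}
This is an inhomogeneous linear system for $\lambda$. The solutions of the corresponding homogeneous system are the \emph{abnormal lifts} of $\gamma$. They depend neither on $g$ nor on the parametrization.

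A \emph{Jacobi field} is a vector field along an extremal that is invariant under the flow. By (\ref{lift}), the vertical Jacobi fields are exactly the abnormal lifts of the geodesic. A covector $\lambda$ is \emph{ample} if the fields $({\rm ad}X)^k\eta$, with $k\geq0$ and $\eta$ vertical, span $T_\lambda T^*M$. A vertical Jacobi field is $\omega$-orthogonal to all these fields. So the geodesic of an ample covector has no nonzero abnormal lift.

Let $\Sigma=\{|h|=\frac12\}$ and $C=\ker\theta\cap T\Sigma$. The bundle $C$ is symplectic and invariant under the flow. It contains the Lagrangian subbundle $V=\{\eta:\la\eta,v\ra=0\}$ of vertical vectors, and $V$ contains the annihilator $K$ of $D$. The map $\sigma$ identifies $V/K$ with $v^\perp\subset D$. For a section $\eta$ of $V$ we have
\begin{equation}\label{vel}
\pi_*[X,\eta]=-\sigma\eta,\qquad \omega(\eta,[X,\eta])=-\sigma(\eta,\eta).
\end{equation}
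In particular $[X,K]\subset V$.

As in \cite{ZL}, put $V^0=V$ and $V^{k+1}=V^k+[X,V^k]$. We call a point of $\Sigma$ \emph{generic} if $V^0,\dots,V^n$ have constant rank near it. Generic points form an open dense set. On this set $W=V^n$ and $\A=W^\angle\subset V$ are subbundles invariant under the flow. Thus $\A(\lambda)$ is the space of initial values of the abnormal lifts, on any short interval, of the geodesic defined by $\lambda$. We extend $\A$ by $\A(c\lambda)=\A(\lambda)$.

The Euler field $E$ satisfies $[X,E]=-X$, and $X,E$ span the complement of $C$. Hence a generic $\lambda$ is ample if and only if $\A(\lambda)=0$.

\medskip
{\bf 2.2 Invariant $2$-forms.} Let $\nu$ be a smooth fiber-preserving map from an open subset of $\Sigma$ to $T^*M$. We call $\nu$ a \emph{multiplier} if
$$\iota_X\,d(\nu^*\theta)=0 .$$
For a multiplier $\nu$ define an operator $B$ on $C$ by $\omega(BY,Y')=d(\nu^*\theta)(Y,Y')$.

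\begin{lemma}\label{B}
The operator $B$ is self-adjoint with respect to $\omega$ and commutes with the flow. For $\eta\in V$ the vector $B\eta$ is the derivative $\partial_\eta\nu$ of $\nu$ along the fiber, and it lies in $V$.
\end{lemma}

{\bf Proof.} Both $2$-forms are invariant under the flow, which gives the first sentence. For vertical $\eta$ we have $d(\nu^*\theta)(\eta,Y)=\la\partial_\eta\nu,\pi_*Y\ra$. Taking $Y=X$ shows that $\partial_\eta\nu\in V$. Taking $Y\in C$ shows that $B\eta=\partial_\eta\nu$. $\Box$

\begin{lemma}\label{exist}
Let $g$ and $\bar g$ be geodesically equivalent. Every nonempty open subset of $\Sigma$ contains a nonempty open subset on which $r=\bar g(v,v)\neq0$ and on which there is a multiplier $\nu$ with the following properties. It sends extremals of $g$ to reparametrized extremals of $\bar g$, and
\begin{equation}\label{nuD}
\nu|_D=|r|^{-1/2}\,\bar g(v,\cdot).
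\end{equation}
\end{lemma}

{\bf Proof.} Work near a generic point with $r\neq0$. Let $\gamma_\lambda$ be the geodesic of $g$ defined by $\lambda$ on a short interval $[0,\epsilon]$. Parametrized by $\bar g$-arc length, it is a geodesic of $\bar g$.

Solve the differential equation in (\ref{lift}) for $\bar g$ along $\gamma_\lambda$, with unknown initial value $\nu$. The first condition in (\ref{lift}) becomes a consistent linear equation $P_\lambda\nu=b_\lambda$ in $L^2([0,\epsilon],\mathbb R^m)$. Its data depend smoothly on $\lambda$, and $\ker P_\lambda=\A(\lambda)$ has constant dimension. So the solution orthogonal to the kernel, for an auxiliary Euclidean structure, is smooth in $\lambda$.

Take this solution on a hypersurface transversal to $X$, and extend it along the extremals of $\bar g$. The resulting map $\nu$ takes values in a level set of $\bar h$ and sends $X$ to a multiple of the Hamiltonian field of $\bar h$. Hence it is a multiplier. $\Box$

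\medskip
{\bf 2.3 The integrals and Weyl's theorem.} We write $L^*\lambda=\lambda\circ L$ and $L^{-*}=(L^*)^{-1}$.

\begin{theor}\label{weyl}
Let $g$ and $\bar g$ be geodesically equivalent metrics of arbitrary signatures on a bracket-generating distribution of rank $m\geq2$. Then for every $t$ the function
$$I_t=g\bigl(\adj(t-L)v,v\bigr)$$
is an integral of the flow of $\vec h$. Every derogatory eigenvalue of $L$ is constant near a regular point. If $g$ and $\bar g$ are conformal, then they are constantly proportional.
\end{theor}

{\bf Proof.} Take $\nu$ from Lemma \ref{exist}. By (\ref{nuD}) the operator $B$ preserves $K$, and it acts on $V/K=v^\perp$ by
$$w\mapsto|r|^{-1/2}\bigl(Sw-r^{-1}g(Sw,v)Sv\bigr).$$
Let $L_v$ be the operator $L$ on $v^\perp$ followed by the orthogonal projection to $v^\perp$. Since $S^{-1}=\delta L$, the inverse of $B$ on $V/K$ is $\kappa L_v$, where $\kappa=\delta|r|^{1/2}$.

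The spectrum of $B$ on $C$ is a finite set which is constant along each extremal. The eigenvalues of $B$ on $V/K$ belong to this set and vary continuously. So the characteristic polynomial of $\kappa L_v$ is constant along extremals.

By Cramer's rule $\det(t-L_v)=I_t/g(v,v)$. For $t=0$ this gives $|\det L_v|=\delta^2|r|=\kappa^2$, so $|\det(\kappa L_v)|=\kappa^{m+1}$. Therefore $\kappa$ is an integral, and then so is $I_t$. By density and homogeneity, $XI_t=0$ on all of $T^*M$.

If $\rho(q)$ is a derogatory eigenvalue, then $\adj(\rho-L)=0$. So $\rho(q)$ is a root of the polynomial $t\mapsto I_t(\lambda)$ for every $\lambda$ over $q$. Hence $\rho$ is constant along non-null geodesics, and $d\rho|_D=0$. Since $D$ is bracket-generating, $\rho$ is constant. The case of scalar $L$ gives the last statement. $\Box$

\medskip
Since $\kappa$ is an integral, $\kappa\nu$ also sends extremals to reparametrized extremals. Extend $\kappa\nu$ to a map $\Phi$ that is homogeneous of degree $1$ on an open cone in $T^*M$. By (\ref{defL}) and (\ref{nuD}),
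\begin{equation}\label{orb}
\Phi(\lambda)|_D=L^{-*}(\lambda|_D),\qquad \Phi_*\vec h=\delta^{-1}\,\vec{\bar h}\circ\Phi .
\end{equation}
This is the orbital map of \cite{Z}, with a different normalization. It need not be unique when $\A\neq0$.

\section{The case of index at most one}

Let $g$ have index at most $1$. We call $\lambda$ \emph{timelike} if $h(\lambda)\neq0$ and $g$ is definite on $v^\perp$. Timelike covectors form a nonempty open cone in each fiber.

\begin{lemma}\label{zero}
Let $\nu$ be a multiplier on an open set of generic timelike points. Suppose that $\nu(\lambda)|_D$ depends only on $\pi(\lambda)$. Then $BW\subset\A$.
\end{lemma}

{\bf Proof.} By Lemma \ref{B} and the assumption, $BV\subset K$. Since $B$ commutes with ${\rm ad}X$ and $[X,K]\subset V$, we get $BV^{k+1}\subset V^k$ for $k\geq0$. By self-adjointness, $B(V^k)^\angle\subset(V^{k+1})^\angle$. So $B$ preserves $W$ and $\A$, and $B^{2n}W\subset\A$.

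Suppose that the lemma is false. Let $j\geq1$ be the largest number for which $B^jW\not\subset\A$ at some point. Then $B^{2j}W\subset\A$, so $J=B^jW+\A$ is isotropic. It is also invariant under the flow. Pass to an open set on which $B^jW\not\subset\A$ and on which $J$ and $J\cap V$ have constant rank.

Let $\eta$ be a section of $J\cap V$. Then $[X,\eta]$ lies in $J$, so $\sigma(\eta,\eta)=0$ by (\ref{vel}). Since $\sigma$ is definite on $V/K$, the section $\eta$ lies in $K$. Hence $[X,\eta]$ lies in $J\cap V$.

Thus $J\cap V$ is an invariant vertical subbundle, and so it is contained in $\A$. In particular $B^jV\subset\A$. Applying ${\rm ad}X$ repeatedly gives $B^jW\subset\A$, a contradiction. $\Box$

\begin{theor}\label{ample}
For a metric of index at most $1$ on a bracket-generating distribution, the ample covectors form an open dense subset of $T^*M$.
\end{theor}

{\bf Proof.} Near a generic timelike point, $\A$ has a frame of sections $\eta$ with $[X,\eta]=0$. For such a section the form $\eta^*\theta=\iota_\eta\omega$ is invariant under the flow and vanishes on $X$. So $\eta$ is a multiplier, and $\eta|_D=0$.

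By Lemmas \ref{B} and \ref{zero}, the derivatives of $\eta$ along the fibers of $\Sigma$ lie in $\A$. Hence the subspace $\A(\lambda)\subset T^*_qM$ locally depends only on $q$. It is therefore the annihilator of a distribution $F\supset D$.

Let $y$ be a section of $F$, and let $\eta(t)$ be an abnormal lift of one of our geodesics. Then $\la\eta,y\ra\equiv0$, and the homogeneous part of (\ref{lift}) gives $\sum u_i\la\eta,[X_i,y]\ra=0$. The velocities $u$ at a given point fill an open piece of a nondegenerate quadric, so they span $D$. Thus $[D,F]\subset F$. It follows that $F=TM$ and $\A=0$.

So ample covectors exist over a dense set of points. Ampleness is an open condition. The non-ample covectors form an algebraic subset of each fiber, because the fields $({\rm ad}X)^k\partial_{p_i}$ have polynomial coefficients in the momenta. The theorem follows. $\Box$

\begin{cor}\label{closed}
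Let $\nu$ be a multiplier as in Lemma \ref{zero}. Then $\nu$ is locally a closed $1$-form on $M$.
\end{cor}

{\bf Proof.} We now know that $W=C$ and $\A=0$, so $B=0$. Hence $\nu$ is locally constant on the fibers and $d(\nu^*\theta)=0$. $\Box$

\section{The case of a single constant eigenvalue}

For a function $u$ we write $\nabla u=\sigma\,du$. We call $u$ \emph{affine} if $\la\lambda,\nabla u\ra$ is an integral. Equivalently, the flow of $\nabla u$ preserves $\sigma$.

\begin{prop}\label{single}
Let $g$ have index at most $1$. Let $L$ be a self-adjoint operator on $D$ of constant Jordan type, with a single constant eigenvalue $\rho\neq0$. Let $\Phi$ be a fiber-preserving map, homogeneous of degree $1$, on an open cone of ample timelike covectors. Suppose that $\Phi(\lambda)|_D=L^{-*}(\lambda|_D)$ and that $\Phi$ sends $\vec h$ to the Hamiltonian field of the cometric $L\sigma$.

Then, near a generic point, $\Phi=(\rho+N)^{-*}$, where $N$ is one of the following operators on $TM$:
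\begin{equation}\label{N}
0,\qquad \pm\nabla u\otimes du,\qquad \nabla u\otimes dw+\nabla w\otimes du .
\end{equation}
Here $u$ and $w$ are affine, $\nabla u\neq0$, $\sigma(du,du)=\sigma(du,dw)=0$ and $\sigma(dw,dw)=\varepsilon=\pm1$.
\end{prop}

{\bf Proof.} Put $Z=\rho L^{-1}-1$ and $c=\rho\Phi(\lambda)-\lambda$. If $Z=0$, then $c$ is an abnormal lift, so $c=0$.

Otherwise $Z$ is a nonzero nilpotent self-adjoint operator on a space of index $1$. Such an operator has exactly one Jordan block of size greater than $1$, and its size is $2$ or $3$. Accordingly,
\begin{equation}\label{Z}
Z=\pm\sigma\ell\otimes\ell\qquad\text{or}\qquad Z=\sigma\ell\otimes e+\sigma e\otimes\ell .
\end{equation}
Here $\ell\neq0$ and $e$ are sections of $D^*$ with $\sigma(\ell,\ell)=\sigma(\ell,e)=0$ and $\sigma(e,e)=\varepsilon$. In the second case $Z^2=\varepsilon\,\sigma\ell\otimes\ell$.

The form $d(c^*\theta)=\rho\,\Phi^*\omega-\omega$ is invariant under the flow. Define an operator $B$, this time on the whole tangent bundle of the cone, by $\omega(B\cdot,\cdot)=d(c^*\theta)$. As in Lemma \ref{B}, it is self-adjoint, it commutes with the flow, and $B\eta=\partial_\eta c$ for vertical $\eta$. By self-adjointness, $\pi_*BY=Z\pi_*Y$ whenever $\pi_*Y\in D$.

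For $j=1,2$ put
$$c_j=B^jE,\qquad \alpha_j=c_j^*\theta=\iota_{c_j}\omega,\qquad k_j=\tfrac12g(Z^jv,v).$$
Then $c_1=c$, $c_j|_D=g(Z^jv,\cdot)$ and $\alpha_j(X)=2k_j$. From $[X,E]=-X$ we get $\mathcal L_X\alpha_j=-\iota_{B^jX}\omega$. Evaluating this on $X$ shows that $k_j$ is an integral.

The field $B^jX-\vec k_j$ is vertical and commutes with $X$. By ampleness it vanishes. Hence $\mathcal L_X\alpha_j=dk_j$, that is,
\begin{equation}\label{EL}
\iota_X\,d\alpha_j=-dk_j .
\end{equation}

Put $a=\ell(v)$, which is nonzero for timelike $v$. Take $j=1$ in the first case of (\ref{Z}) and $j=2$ in the second. Then $k_j=\pm\frac12a^2$, so $a$ is an integral. Moreover $c_j=\pm a\nu$ with $\nu|_D=\ell$. Since $(\nu^*\theta)(X)=a$, equation (\ref{EL}) reads
$$-a\,da+a\,\iota_Xd(\nu^*\theta)=-a\,da .$$
So $\nu$ is a multiplier. By Corollary \ref{closed}, $\nu=du$ for a function $u$, and $u$ is affine. In the first case this gives $c=\pm a\,du$.

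In the second case put $b=e(v)$. Then $k_1=ab$, so $b$ is an integral. The map $\nu'=(c-b\,du)/a$ satisfies $\nu'|_D=e$. By (\ref{EL}),
$$\iota_X\,d(\alpha_1-b\,du)=-d(ab)+a\,db=-b\,da .$$
The left-hand side also equals $-b\,da+a\,\iota_Xd(\nu'^*\theta)$. So $\nu'$ is a multiplier, $\nu'=dw$ with $w$ affine, and $c=a\,dw+b\,du$.

In both cases $\rho\Phi=(1+\tilde Z)^*$, where $\tilde Z$ has the form (\ref{N}). Then $N=\rho(\tilde Z^2-\tilde Z)$ has the same form after a constant linear change of $u$ and $w$. In the second case the new functions are $-\rho u$ and $w-\varepsilon u/2$. $\Box$

\medskip
The functions $u$ and $w$ give simple coordinates. The fields $\nabla u$ and $\nabla w$ commute, because $\nabla u$ preserves $\sigma$ and $dw$. So there are coordinates $(u,s,x)$, respectively $(u,s,w,x)$, in which $\nabla u=\partial_s$ and $\nabla w=\varepsilon\partial_w$. This leads to the following definition.

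\begin{defin}\label{block}
A block with eigenvalue $\rho\neq0$ is a manifold with a bracket-generating distribution, a cometric on it with Hamiltonian $k$, and an operator $\rho+N$, of one of three types:
\begin{description}
\item[(a)] $N=0$, and the cometric is arbitrary;
\item[(b)] $k=p_up_s+H$ and $N=\pm\partial_s\otimes du$;
\item[(c)] $k=p_up_s+\frac12\varepsilon p_w^2+H$ and $N=\partial_s\otimes dw+\varepsilon\,\partial_w\otimes du$.
\end{description}
Here $H$ is a quadratic form in $(p_s,p_x)$ whose coefficients depend only on $(u,x)$.
\end{defin}

Types (b) and (c) are nonholonomic versions of Brinkmann's plane-fronted waves.

\section{The classification near a regular point}

Let $g_0$ be a pseudo-Riemannian metric with Levi-Civita connection $\nabla$, and let $L_0$ be an invertible self-adjoint operator. By a theorem of Sinjukov \cite{S}, the metric obtained from $(g_0,L_0)$ by (\ref{defL}) is geodesically equivalent to $g_0$ if and only if
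\begin{equation}\label{sin}
(\nabla_xL_0)y=\tfrac12\bigl(g_0(\zeta,y)\,x+g_0(x,y)\,\zeta\bigr)
\end{equation}
for some vector field $\zeta$. In that case $\zeta$ is the gradient of $\tr L_0$. We call $(g_0,L_0)$ a \emph{classical pair} if (\ref{sin}) holds. Normal forms of classical pairs are given in \cite{LC,BM2}.

\begin{theor}\label{main}
Let $q_0$ be a regular point for two metrics $g,\bar g$ on a bracket-generating distribution $D$. Assume that
\begin{itemize}
\item[$(*)$] every derogatory eigenvalue of $L$ at $q_0$ is real, and $g$ has index at most $1$ on its root space.
\end{itemize}
Then $g$ and $\bar g$ are geodesically equivalent at $q_0$ if and only if, near $q_0$,
$$M=M_0\times M_1\times\dots\times M_p,\qquad D=TM_0\oplus D_1\oplus\dots\oplus D_p,$$
\begin{equation}\label{nf}
L=L_0\oplus L_1\oplus\dots\oplus L_p,\qquad
\sigma=\sigma_0+\sum_{j=1}^p\chi(L_j)^{-1}\sigma_j,\qquad \chi(t)=\det(t-L_0),
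\end{equation}
where the following two conditions hold:
\begin{enumerate}
\item $\sigma_0$ is the cometric of a classical pair $(g_0,L_0)$ on $M_0$, which may be a point;
\item $(M_j,D_j,\sigma_j,L_j)$, $1\leq j\leq p$, are blocks whose eigenvalues $\rho_j$ are distinct and are not eigenvalues of $L_0$.
\end{enumerate}
Condition $(*)$ holds automatically if $g$ has index at most $1$, whatever the signature of $\bar g$.
\end{theor}

The last sentence holds because the root spaces of $L$ are nondegenerate and mutually orthogonal, and a pair of conjugate non-real eigenvalues of algebraic multiplicity $d$ spans a subspace of signature $(d,d)$. Formula (\ref{nf}) has the same shape as the gluing formula of \cite{BM1}.

\medskip
{\bf Proof.} We begin with the ``only if'' part. Let $\rho_1,\dots,\rho_p$ be the derogatory eigenvalues. They are constant by Theorem \ref{weyl}. Let $D_1,\dots,D_p$ be their root spaces, and let $D_0$ be the sum of the other root spaces. Put $L_j=L|_{D_j}$. The operator $L_0$ has a cyclic vector. Let $T_j$ be the module generated by the iterated brackets of sections of $D_j$.

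For $j\geq1$ let $\sigma_j$ be $\chi(L_j)$ times the $D_j$-part of $\sigma$. Its index is at most $1$. Indeed, $\chi(L_j)$ is a nonzero scalar times a unipotent operator, and the latter has a self-adjoint square root. For a function $f$ analytic near $\rho_j$ put
$$k_j^f(\lambda)=\tfrac12\la\lambda,f(L_j)\sigma_j\lambda\ra .$$

\begin{lemma}\label{prep}
The following statements hold near $q_0$.
\begin{enumerate}
\item $[D_i,D_j]\subset D$ for $i\neq j$, and $[D_0,D_0]\subset D$.
\item $TM=D_0+T_1+\dots+T_p$.
\item Each $k_j^f$ is an integral of both $\vec h$ and $\vec{\bar h}$.
\item The coefficients of $\chi$, and hence $\delta$, are constant along $D_j$ for $j\geq1$.
\end{enumerate}
\end{lemma}

{\bf Proof.} 1. For $\xi$ annihilating $D$ put $\Omega(x,y)=\la\xi,[x,y]\ra$, where $x,y\in D$. Replace $\lambda$ by $\lambda+\xi$ in the identity $XI_t=0$. This gives $\Omega(v,\adj(t-L)v)=0$. The coefficient of $t^{m-2}$ gives $\Omega(v,Lv)=0$, that is, $\Omega(Lx,y)=\Omega(x,Ly)$. Hence different root spaces are $\Omega$-orthogonal. Also $\Omega(L^ax,L^bx)=0$ for all $a,b$, so $\Omega$ vanishes on the cyclic space $D_0$.

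2. Let $j\geq1$. By statement 1, the module $D+T_j$ is stable under brackets with $D_j$. By the Jacobi identity it is stable under brackets with $T_j$. So $[D,T_j]\subset D+T_j$. Thus $D+\sum_{j\geq1}T_j$ is stable under brackets with $D$, and it spans $TM$ at every point.

3. Divide $I_t$ by the factors $(t-\rho_j)^{\dim D_j}$, which have constant coefficients. We see that
\begin{equation}\label{res}
\chi(t)\,g\bigl((t-L)^{-1}v,v\bigr)
\end{equation}
is an integral of $\vec h$. Multiplying by $f(t)$ and taking the residue at $\rho_j$ gives $2k_j^f$. The same construction for the pair $(\bar g,g)$ replaces $\sigma_j$ by a constant multiple of $L_j^{1-\dim D_0}\sigma_j$. So it produces the same family of functions.

4. Differentiate (\ref{res}) along $X$ at a covector with $v\in D_j$. The other components of $v$ enter quadratically and do not contribute. So $\dot\chi a+\chi\dot a=0$. Here $\dot\chi=d\chi(v)$, and $a(t)$ is the $D_j$-part of $g((t-L)^{-1}v,v)$.

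The rational functions $a$ and $\dot a$ have no poles other than $\rho_j$. For generic $v\in D_j$ the function $a$ does not vanish at any root of $\chi$. Hence $\chi$ divides $\dot\chi$. Since $\deg\dot\chi<\deg\chi$, we get $\dot\chi=0$. $\Box$

\medskip
On an open dense set each $T_j$ has constant rank, and it is tangent to a foliation. On every leaf, $\sigma_j$ is a cometric of index at most $1$ on the bracket-generating distribution $D_j$. Restriction of covectors to a leaf sends the trajectories and the vertical Jacobi fields of $k_j^f$ to those of the restricted Hamiltonian.

By Theorem \ref{ample}, the covectors whose restrictions to all the $T_j$, $j\geq1$, are ample form an open dense set. The covectors whose restrictions are all timelike form an open set that meets every fiber. So, over any given open subset of $M$, we can choose an open cone $\mathcal U$ of generic covectors that have both properties and on which a map $\Phi$ satisfying (\ref{orb}) is defined.

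\begin{lemma}\label{inter}
On $\mathcal U$ we have $\A=0$. Moreover, for each $j\geq1$ the map $\Phi$ sends the Hamiltonian field $\vec k$ of the cometric $\sigma_j$ to the Hamiltonian field $\vec k'$ of the cometric $L_j\sigma_j$.
\end{lemma}

{\bf Proof.} Let $\eta$ be a section of $\A$ commuting with $X$. The field $[\vec k,\eta]$ commutes with $X$, by statement 3 of Lemma \ref{prep}. It is vertical, because $\sigma_j\eta=0$. So it is a section of $\A$.

Thus $\A$ is invariant under the flow of $\vec k$, and its elements extend to vertical Jacobi fields of $\vec k$. By ampleness on the leaves, they annihilate $T_j$. They also annihilate $D_0$. Statement 2 of Lemma \ref{prep} gives $\A=0$.

Now consider $Y=\Phi_*\vec k-\vec k'\circ\Phi$. By (\ref{orb}) both terms project to $\sigma_j\lambda$, so $Y$ is vertical. Again by (\ref{orb}),
$$\Phi\bigl(e^{tX}e^{s\vec k}\lambda\bigr)=e^{\tau\vec{\bar h}}\,\Phi\bigl(e^{s\vec k}\lambda\bigr),\qquad
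\tau=\int_0^t\delta^{-1}\bigl(e^{t'X}e^{s\vec k}\lambda\bigr)\,dt' .$$
The field $\vec k$ commutes with $X$ and annihilates $\delta$, so $\tau$ does not depend on $s$. Hence $\Phi_*\vec k$ is a Jacobi field of $\vec{\bar h}$. The field $\vec k'$ is one as well. So $Y$ is an abnormal lift of the geodesic, and $Y=0$. $\Box$

\begin{lemma}\label{lin}
Near $q_0$ the $T_j$ with $j\geq1$ have constant rank, and
$$TM=D_0\oplus T_1\oplus\dots\oplus T_p .$$
Near every point of an open dense set, $L$ extends to an operator on $TM$ such that $\Phi=L^{-*}$ satisfies (\ref{orb}) for all covectors. On the leaves of $T_j$ this extension equals $\rho_j+N_j$, with $N_j$ as in (\ref{N}).
\end{lemma}

{\bf Proof.} By Lemma \ref{inter}, the restriction $\Phi(\lambda)|_{T_j}$ is the initial value of an extremal of $L_j\sigma_j$ over the $\sigma_j$-geodesic defined by $\lambda|_{T_j}$. By ampleness, it depends only on $\lambda|_{T_j}$. So Proposition \ref{single} applies on each leaf.

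After shrinking $\mathcal U$, we obtain operators $\tilde L_j=\rho_j+N_j$ on $T_j(q)$ such that
$$\la\Phi(\lambda),y\ra=\la\lambda,\tilde L_j^{-1}y\ra,\qquad y\in T_j(q),$$
for all $\lambda$ in an open subset of $T_q^*M$. By (\ref{orb}) the same formula holds on $D_0$, with $\tilde L_0=L_0$.

Hence a relation $y_0+\dots+y_p=0$, with $y_0\in D_0$ and $y_j\in T_j$, implies $\sum\tilde L_j^{-1}y_j=0$. The spectra of the $\tilde L_j$ are disjoint, so iterating this implication gives $y_j=0$ for all $j$. Thus the sum is direct on a dense set.

The ranks of the $T_j$ are lower semicontinuous, and the sum equals $TM$ at every point. So the sum is direct everywhere and the ranks are constant.

Finally, on $\mathcal U$ the map $\Phi$ is linear, with smooth coefficients. For linear $\Phi$ the identity (\ref{orb}) is polynomial in $\lambda$. So it holds on entire fibers. $\Box$

\begin{lemma}\label{net}
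We have $[D_i,D_j]\subset D_i+D_j$ for $i\neq j$, and $D_0$ is integrable. On the leaves of $D_0$ the restrictions of $g$ and $L$ form a classical pair.
\end{lemma}

{\bf Proof.} By continuity it is enough to work where $L$ is extended as in Lemma \ref{lin}. The operator $N_j$ has the same image on $T_j$ as on $D_j$. So we can choose a complement to $D_j$ in $T_j$ inside $\ker N_j$. The sum $\mathcal Z$ of these complements is an $L$-invariant complement to $D$.

Let $[x,y]_D$ be the projection of the bracket to $D$ along $\mathcal Z$. The Koszul formula with this bracket defines partial connections $\nabla$ and $\bar\nabla$ on $D$. They preserve $g$ and $\bar g$ respectively, and both satisfy $\nabla_xy-\nabla_yx=[x,y]_D$.

By (\ref{lift}), a geodesic of $g$ satisfies $\nabla_vv=0$ at any moment when its covector annihilates $\mathcal Z$. The same holds for $\bar g$. The map $\Phi$ preserves the annihilator of $\mathcal Z$ and multiplies velocities by $\delta$. With $\varphi=d\log\delta$ this gives $\bar\nabla_vv-\nabla_vv=-\varphi(v)v$. Therefore
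\begin{equation}\label{proj}
\bar\nabla_xy=\nabla_xy-\tfrac12\bigl(\varphi(x)y+\varphi(y)x\bigr).
\end{equation}
The identity $\bar\nabla(\delta L\sigma)=0$ now becomes
\begin{equation}\label{sinD}
(\nabla_xL)y=\tfrac12\bigl(g(\zeta,y)\,x+g(x,y)\,\zeta\bigr),\qquad \zeta=L\sigma\varphi,\quad x,y\in D .
\end{equation}
By (\ref{sinD}), $(\nabla_{Lx}L)y-(\nabla_{Ly}L)x=L\bigl((\nabla_xL)y-(\nabla_yL)x\bigr)$. In terms of brackets this is the Nijenhuis identity
$$[Lx,Ly]_D-L[Lx,y]_D-L[x,Ly]_D+L^2[x,y]_D=0 .$$

Let $l\neq i,j$, where $i=j$ is allowed. The $D_l$-component of $[x,y]_D$, for $x\in D_i$ and $y\in D_j$, is a tensor. Let $L',L'',L'''$ denote the actions of $L$ on its two arguments and on its value. The Nijenhuis identity says that the tensor is annihilated by $(L'-L''')(L''-L''')$. This operator is invertible, because the spectra are disjoint. So the tensor vanishes. Together with statement 1 of Lemma \ref{prep}, this proves the first sentence.

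By statement 4 of Lemma \ref{prep}, $\zeta\in D_0$. For $x,y\in D_0$, the $D_0$-component of $\nabla_xy$ is given by the Levi-Civita connection of the leaf. So the $D_0$-component of (\ref{sinD}) is (\ref{sin}). $\Box$

\medskip
In particular $T_0=D_0$. By Lemma \ref{net}, $D_i+T_j$ is stable under brackets with $D_j$, and hence with $T_j$. So $T_i+T_j$ is stable under brackets with $D_i$ and $D_j$, and it is involutive. Therefore there are coordinates $(x_0,\dots,x_p)$ near $q_0$ in which $T_j$ is tangent to the $x_j$-directions. Let $p_j$ be the corresponding groups of momenta.

Write $h=\sum h_i$, where $h_i$ is quadratic in $p_i$. Take $i\neq j$ with $j\geq1$, and consider the identity $\{h,k_j^f\}=0$.

The terms of degree $1$ in $p_i$ and degree $2$ in $p_j$ say that the coefficients of $k_j^f$ are constant along $D_i$. So they do not depend on $x_i$. Hence $\sigma_j$ and $L_j$ depend only on $x_j$.

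The terms of degree $2$ in $p_0$ and degree $1$ in $p_j$ say that $h_0$ does not depend on $x_j$. The same holds for the $D_0$-part of $\bar h$, and for $\delta$. Hence $\sigma_0$ and $L_0$ depend only on $x_0$. This proves (\ref{nf}), and Lemma \ref{net} gives condition 1.

It remains to check that $M_j$ is a block near the projection of $q_0$. By Lemma \ref{lin} this is true on an open dense subset of $M_j$. The forms $\ell$ and $e$ in (\ref{Z}) are smooth near $q_0$, and on this dense subset they are restrictions of closed $1$-forms.

A closed form $\beta$ satisfies $\beta([x,y])=x\beta(y)-y\beta(x)$. So its values on iterated brackets of sections of $D_j$ are given by universal differential expressions in $\beta|_{D_j}$. Such brackets contain a frame of $TM_j$ near any point. Hence the closed forms extend smoothly, and their properties persist by continuity. The coordinates described before Definition \ref{block} give condition 2.

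\medskip
We turn to the ``if'' part. Extend $L$ to $TM$ by means of Definition \ref{block}. We check that $\Phi=L^{-*}$ satisfies (\ref{orb}). With $t$ as the variable of the functions in the superscripts,
$$h=h_0+\sum_jk_j^{1/\chi},\qquad \bar h=\bar h_0+\delta\sum_jk_j^{t/\chi}.$$
Here $\delta$ is a constant multiple of $|\det L_0|$, and $\bar h_0$ is the Hamiltonian of $\delta L_0\sigma_0$.

Consider first the component along $T^*M_j$, with $j\geq1$. We must show that $L_j^{-*}$ sends the Hamiltonian field of $k_j^f$ to that of $k_j^{tf}$. For type (a) this follows from homogeneity.

For types (b) and (c) we have $k_j^f=f(\rho_j)H+Q^f$, where $Q^f$ is a quadratic form in $p_u,p_s,p_w$ with constant coefficients. The flow of $Q^f$ moves the base point with constant velocity and fixes the momenta, and the claim for $Q^f$ is immediate. The map $L_j^{-*}$ divides $p_s$ and $p_x$ by $\rho_j$, and it divides the covectors $du$ and $dx$ by $\rho_j$. So it sends $\vec H$ to $\rho_j\vec H$. This proves the claim.

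Consider now the component along $T^*M_0$. Equation (\ref{sin}) implies (\ref{proj}) on $M_0$, so the terms $h_0$ and $\bar h_0$ satisfy (\ref{orb}). The remaining terms act as potentials on $M_0$. Since $k_j^{t/\chi}\circ\Phi=k_j^{1/(t\chi)}$, it is enough to prove that for $t$ near $\rho_j$
\begin{equation}\label{pot}
L_0^{-*}\,d\frac1{\chi(t)}=\delta^{-1}\,d\frac{\delta}{t\chi(t)} .
\end{equation}
By (\ref{sin}), $d\log\chi(t)$ takes the value $\tr\bigl((L_0-t)^{-1}\nabla_xL_0\bigr)=g_0\bigl(\zeta,(L_0-t)^{-1}x\bigr)$ on $x$. Therefore
$$(L_0-t)^*d\log\chi(t)=g_0(\zeta,\cdot)=L_0^*\,d\log\delta ,$$
and this is equivalent to (\ref{pot}).

So the invertible map $\Phi$ sends all extremals of $g$, including the null ones, to reparametrized extremals of $\bar g$. The theorem is proved. $\Box$

\medskip
We say that $D$ is a \emph{product} on an open set if this set is a product of two manifolds and $D$ is the sum of distributions of positive rank on the factors.

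\begin{cor}\label{rigid}
Suppose that $D$ is not a product on any open set. For example, $D$ may be contact, or have rank $2$ with $n\geq3$. If $g$ has index at most $1$, then every metric that is geodesically equivalent to $g$ at all points is a constant multiple of $g$.
\end{cor}

{\bf Proof.} Near a regular point the decomposition in Theorem \ref{main} has a single factor of positive dimension. This factor is not $M_0$, because $TM_0$ is a product. It is not of type (b) or (c), because there $\partial_s$ lies in $D$ and preserves $D$, so that $D$ splits off a line. Hence $L$ is scalar on a dense set, and so everywhere. Now apply Theorem \ref{weyl}. $\Box$

\section{The case of index two}

\begin{theor}\label{counter}
Let $a,b\geq2$ and $a+b\geq5$. There is a bracket-generating distribution with two real analytic metrics of signature $(a,b)$ such that:
\begin{enumerate}
\item the metrics have the same parametrized geodesics;
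\item $L$ is diagonalizable, with two distinct constant real eigenvalues;
\item one of the two eigendistributions is already bracket-generating.
\end{enumerate}
In particular the pair has the form (\ref{nf}) near no point.
\end{theor}

{\bf Proof.} On $\mathbb R^9$ with coordinates $(x_1,x_2,y_1,y_2,z)$, $z\in\mathbb R^5$, put
$$X_1=\partial_{x_1},\quad X_2=\partial_{x_2}+\sum_{i=1}^5A_i(x)\partial_{z_i},\quad Y_1=\partial_{y_1},\quad Y_2=\partial_{y_2},\quad U=\partial_{z_4}-\partial_{z_5}.$$
Here the $A_i$ are polynomials with $\partial_{x_1}A=(1,x_1,x_2,x_1^2,x_2^2)$. Let $D$ be spanned by these five fields. The iterated brackets of $X_1$ and $X_2$ span all the $\partial_{z_i}$. So $X_1,X_2,Y_1,Y_2$ are already bracket-generating.

Let $P_i=\la\lambda,X_i\ra$, and let $\xi\in\mathbb R^5$ be the momentum conjugate to $z$. For $c\neq0$ put
$$h_c=P_1p_{y_1}+P_2p_{y_2}+\tfrac12c\,(\xi_4-\xi_5)^2 .$$
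The signature is $(3,2)$ for $c>0$ and $(2,3)$ for $c<0$. Put $\beta_\xi=\xi_1+\xi_2x_1+\xi_3x_2+\xi_4x_1^2+\xi_5x_2^2$. Along an extremal, $\xi$ and $\dot x_i=p_{y_i}$ are constant, $\dot y_i=P_i$, and
$$\ddot y_1=-\beta_\xi(x)\dot x_2,\qquad \ddot y_2=\beta_\xi(x)\dot x_1,\qquad
\dot z=A(x)\dot x_2+c\,(\xi_4-\xi_5)(0,0,0,1,-1).$$

The curve $x(t)$ lies on a line $l_1x_1+l_2x_2+l_0=0$ with $(l_1,l_2)\neq0$. Define $\eta\in\mathbb R^5$ by
$$\beta_\eta=(l_1x_1+l_2x_2+l_0)(l_1x_1-l_2x_2).$$
This is possible because the product has no term $x_1x_2$. Then $\beta_\eta$ vanishes along $x(t)$, while $\eta_4-\eta_5=l_1^2+l_2^2\neq0$.

Given $c'\neq0$, choose $s$ so that $\xi'=\xi+s\eta$ satisfies $c'(\xi'_4-\xi'_5)=c(\xi_4-\xi_5)$. Then the same curve $(x,y,z)(t)$ solves the equations for $h_{c'}$ with the momentum $\xi'$. So all the $h_c$ have the same parametrized geodesics.

For distinct $c,c'$ of the same sign, the eigendistributions of $L$ are ${\rm span}(X_1,X_2,Y_1,Y_2)$ and $\mathbb RU$. This proves the theorem for $a+b=5$. For the other signatures, add the same flat factor to both metrics. $\Box$

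\begin{remark}
In the example on $\mathbb R^9$ the only derogatory eigenvalue has a root space of signature $(2,2)$. So the bound on the index in $(*)$ cannot be raised. If we omit $U$, we obtain a metric of signature $(2,2)$ on a bracket-generating distribution for which $\eta$ gives a nonzero abnormal lift of every geodesic. So Theorem \ref{ample} is sharp as well. By Theorem \ref{weyl}, the integrals $I_t$ and Weyl's theorem survive in all these cases.
\end{remark}

\end{document}
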